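# Upper and lower Wegner estimates and smoothness of the density of states for the Anderson–Bernoulli model in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model on $\mathbb Z^d$, $d\ge3$, with an arbitrary non-degenerate, compactly supported single-site distribution. We prove that the integrated density of states is infinitely differentiable near the bottom of the spectrum. Under a mild condition, which every finitely supported distribution satisfies, the density of states is also strictly positive there. In particular, both of Wegner's bounds hold for Bernoulli potentials in this regime. The main new tools are a lower bound on the number of sites at which a solution has a prescribed size, and a deformed Gaussian integral which handles all resonances at once.

## 1. Introduction and results

Wegner [We] argued that the density of states (DOS) of a disordered system neither diverges nor vanishes inside the spectrum. His upper bound became a standard tool. The lower bound was established on the lattice in [J, HM]. For continuum operators it was proved in the localised regime in [DGHKM] and without localisation by Gebert [G]. Smoothness in the localised regime is known for smooth single-site densities [DKM]. All these proofs integrate over a coupling constant which has a density, so the DOS inherits its regularity from the potential.

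For a binary alloy there is no regularity to inherit. In one dimension and at large coupling, the integrated density of states (IDOS) is not Lipschitz continuous [ST] and has a singular component [CKM]. For certain small couplings it is differentiable [B]. In higher dimensions, localisation near the spectral edge was proved in [BK, GK] on $\mathbb R^d$, in [DS, LZ] on $\mathbb Z^2$ and $\mathbb Z^3$, and recently in [LLZ] on every $\mathbb Z^d$. The moduli of continuity of the IDOS which we know from this literature are of logarithmic type [CS, GK, I]. Chulaevsky [C] obtained smoothness for single-site potentials of infinite range, where the potential itself is smoothed by an infinite convolution.

We show that for $d\ge3$ the tails of the wave functions produce such a smoothing, even for independent Bernoulli potentials.

### 1.1. The model

Let $d\ge3$ and $H=-\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $-\Delta u(x)=\sum_{y\sim x}(u(x)-u(y))$. We assume:

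**(V1)** The $V_x$ are independent with common law $P_0$. The support of $P_0$ is compact, has at least two points, and has minimum $0$.

For the lower bound we also assume:

**(V1')** There is $C_0$ such that $P_0([0,v])\ge v^{C_0}$ for all small $v>0$.

Both hold for $P_0=(1-p)\delta_0+p\delta_\lambda$ with any $0<p<1$ and $\lambda>0$. The almost sure spectrum contains $[0,4d]$. The IDOS and the averaged Green function are
$$N(E)=\mathbb E\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle,\qquad m(z)=\mathbb E\langle\delta_0,(H-z)^{-1}\delta_0\rangle .$$
We write $H_{\mathbb T}$ and $m_{\mathbb T}$ for the same objects on a discrete torus $\mathbb T$.

### 1.2. Smoothness and strict positivity of the DOS

**Theorem 1.1.** *Assume (V1). There is $E_0>0$ such that $N$ is infinitely differentiable on $(-\infty,E_0)$.*

**Theorem 1.2.** *Assume (V1) and (V1'). There is $E_1\in(0,E_0)$ such that the DOS $n=N'$ satisfies*
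$$n(E)\ge\exp\big(-E^{-500d^2}\big)\qquad\text{for all }0<E\le E_1 .$$

**Corollary 1.3.** *Assume (V1) and (V1'), and let $I\subset(0,E_1]$ be a compact interval. There are $C_\pm>0$ such that*
$$C_-|J|\,|\mathbb T|\le\mathbb E\operatorname{Tr}1_J(H_{\mathbb T})\le C_+|J|\,|\mathbb T|$$
*for all tori of sufficiently large side $\mathcal L$ and all intervals $J\subset I$ with $|J|\ge\exp(-\mathcal L^{1/4})$.*

**Remarks 1.4.** (i) For Bernoulli potentials some restriction on $|J|$ is necessary, since $H_{\mathbb T}$ has only finitely many realisations.

(ii) Conjugation with $(-1)^{x_1+\dots+x_d}$ gives the analogous theorems at the top of the spectrum.

(iii) We do not treat $d=2$, the bulk of the spectrum, or continuum operators.

### 1.3. Approximation of the averaged Green function

The results rest on the following estimate. Put $\beta=1/200$.

**Theorem 1.5.** *Assume (V1). There are $E_0,L_0>0$ with the following property. Let $|E|\le E_0$, $L\ge L_0$ and $\varepsilon=e^{-L}$, and let $\mathbb T$ have side $\lceil L^3\rceil$. Then there is a polynomial $P$ of degree at most $L$ with*
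$$|m(z)-m_{\mathbb T}(z)|+|m_{\mathbb T}(z)-P(z)|\le e^{-L^{1+\beta}}\quad\text{on }\ \mathbb B=\{z:|z-E-2i\varepsilon|\le\varepsilon\}.$$

**Remarks 1.6.** (i) The error is smaller than every power of $\varepsilon$. We therefore cannot discard multiple resonances, and we keep up to $L^{1+2\beta}$ of them. The Green function becomes an oscillatory integral over a space of solutions of that dimension. A contour deformation makes the absolute mass of this integral at most $\exp(L^{1+3\beta})$. Each large solution has size close to one at many sites, and averaging over these sites gains a factor $\exp(-cL^{1+4\beta})$.

(ii) Several ingredients have predecessors. Gaussian integrals were used for smoothness in [CK], and free sites come from [BK]. The cone property and its iteration appear in [LZ, Kr]. Probabilistic estimates uniform over a space of solutions are central in [DS, LLZ]. Appendix A develops Imbrie's idea [I] of removing resonances by one influential site per shell. The deformation in Section 2.5 is of Cauchy–Fantappiè type.

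## 2. Proof of Theorem 1.5

Constants $c,C>0$ depend only on $d$ and $P_0$. We write $|x|$ for the maximum norm, $\Lambda_r(x)=\{y:|y-x|\le r\}$, $\Lambda_r=\Lambda_r(0)$ and $\|u\|_X=\max_X|u|$. Norms without index are Euclidean or operator norms. The restriction $1_XH1_X$ is denoted by $H_X$. We use four known facts.

* *Bernoulli decomposition* [AGKW]. We may write $V_x=v_x+b_x\sigma_x$. The *pairs* $(v_x,b_x)$ are iid and bounded, with $v_x\ge0$ and $b_x\ge b>0$. The *bits* $\sigma_x\in\{0,1\}$ are iid with mean $p\in(0,1)$ and independent of the pairs.
* *Lifshitz bound* [K]. If $\mu$ is small and $\Lambda$ is a cube or torus of side at least $\mu^{-1/2}$, then $\mathbb P(\inf\operatorname{spec}H_\Lambda\le\mu)\le|\Lambda|e^{-c\mu^{-d/2}}$. This uses only independence, $V\ge0$, and a lower bound on $\mathbb P(V_x\ge b)$.
* *Combes–Thomas bound* [K]. If $H_X-E\ge\mu\in(0,1]$, then $|(H_X-E)^{-1}(x,y)|\le C\mu^{-1}e^{-c\mu|x-y|}$.
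* *Sign patterns* [Wa]. A family of $j$ real polynomials of degree at most two on $\mathbb R^i$ realises at most $(Cj)^i$ sign patterns.

### 2.1. Regular sites and free sites

Fix $E\in[-1,1]$. A site $x$ is *$\ell$-regular* if every function $u$ satisfies
$$|u(x)|\le e^{\ell^{1/4}}\|(H-E)u\|_{\Lambda_\ell(x)}+e^{-\ell^{3/4}}\|u\|_{\Lambda_{\ell+1}(x)}.\tag{2.1}$$
This depends only on $V$ in $\Lambda_\ell(x)$. Let $p_\ell$ be the probability that it fails.

**Lemma 2.1.** *There are $E_0>0$ and $\nu\in(0,\frac1{10})$ such that $p_\ell\le e^{-\ell^\nu}$ for all large $\ell$ and all $|E|\le E_0$.*

The proof is in Appendix A. It uses Sections 2.1–2.3, which do not depend on the lemma. In these sections $\ell$ is any large integer,
$$A=e^{\ell^{1/4}},\qquad\theta=e^{-\ell^{1/2}},$$
and $H=H_{\mathbb T}$ for a torus of side at least $100\ell$ with $|\mathbb T|\le A$. We constantly use $A^C\ll\theta^{-c}$ and $e^{-\ell^{3/4}}\ll\theta^C$.

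Independently of everything else, mark each site with probability $\ell^{-d}$. A site $x$ is *free* if it is the only marked site in $\Lambda_{10\ell}(x)$. This has probability at least $c\ell^{-d}$, independently for sites more than $20\ell$ apart. Hence, for every fixed set $X$,
$$\mathbb P\big(X\text{ has fewer than }c|X|\ell^{-2d}\text{ free sites}\big)\le e^{-c|X|\ell^{-2d}}.\tag{2.2}$$

Let $\mathcal F$ be generated by the marks, the pairs, and the bits at non-free sites. Let $T$ be the set of sites which fail to be $\ell$-regular for some choice of the free bits. It is $\mathcal F$-measurable. If $x\in T$, then $x$ is irregular after changing at most one bit in $\Lambda_\ell(x)$. The latter is a local event of probability at most $C\ell^dp_\ell$. Choosing separated sites of $T$ gives
$$\mathbb P(|T|>t)\le e^{-t/(5\ell)^d}\qquad\text{if }C\ell^d|\mathbb T|p_\ell\le e^{-1}.\tag{2.3}$$

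### 2.2. Reduction to a finite matrix

Let $T$ be any set and $T_j$ its $30j\ell$-neighbourhood. Call a configuration *admissible* if all sites outside $T$ are $\ell$-regular.

**Lemma 2.2.** *For admissible configurations there is a real matrix $Z:\mathbb C^\rho\to\ell^2(T_1)$ with $\rho\le|T|$ and $\frac12\|\phi\|\le\|Z\phi\|\le\|\phi\|$. It depends only on $T$, the pairs, and the bits in $T_2$. The operator $\hat G=(H+ZZ^{\mathsf T}-E)^{-1}$ satisfies $\|\hat G\|\le\theta^{-2}$ and, for $x\notin T_3$,*
$$|\hat G(x,y)|\le2A\ \text{ for all }y,\qquad|\hat G(x,y)|\le2Ae^{-\ell^{3/4}}\ \text{ if }|x-y|>\ell.\tag{2.4}$$

*Proof.* Let $H^*$ belong to the lexicographically first admissible choice of bits with the given values in $T_2$. Let $\Pi$ be its spectral projection on $[E-\theta,E+\theta]$, with real orthonormal eigenbasis $\psi_1,\dots,\psi_\rho$.

If $u\in\operatorname{ran}\Pi$ vanishes on $T$, then (2.1) gives $\|u\|_{\mathbb T}\le2A\theta\|u\|$, so $u=0$. Thus $\rho\le|T|$. Outside $T$ we have $|\psi_i(x)|\le2A\theta\|\psi_i\|_{\Lambda_{\ell+1}(x)}$, so $|\psi_i|\le\theta^{10}$ outside $T_1$. Set $Z\phi=1_{T_1}\sum\phi_i\psi_i$. Then $\|ZZ^{\mathsf T}-\Pi\|\le\theta^9$, and hence $\|(H^*+ZZ^{\mathsf T}-E)^{-1}\|\le2/\theta$.

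Let $f=(H+ZZ^{\mathsf T}-E)u$. Outside $T_2$, (2.1) gives $|u|\le A\|f\|+e^{-\ell^{3/4}}\|u\|$. Since $H-H^*$ is supported there,
$$\tfrac\theta2\|u\|\le\|f\|+CA\big(A\|f\|+e^{-\ell^{3/4}}\|u\|\big).$$
This bounds $\hat G$. The first estimate in (2.4) now follows for all $x\notin T_2$. One more application of (2.1) gives the second. ∎

Put $M=1-Z^{\mathsf T}\hat GZ$ and $u_\phi=\hat GZ\phi$. Then
$$(H-E)u_\phi=ZM\phi,\qquad c\|\phi\|\le\|u_\phi\|\le\theta^{-2}\|\phi\|.\tag{2.5}$$
Suppose $H$ has an eigenvalue within $\delta\le1/(2\|\hat G\|)$ of $E$, with normalised eigenvector $\psi$. For $\phi=Z^{\mathsf T}\psi$ we have $\psi=\hat G(H-E)\psi+u_\phi$ and $M\phi=Z^{\mathsf T}\hat G(H-E)\psi$. Hence
$$\phi\ne0,\qquad\|M\phi\|\le2\|\hat G\|^2\delta\|\phi\|.\tag{2.6}$$

### 2.3. Dependence on the free bits

Return to the random set $T$. Let $F$ be a set of free sites outside $T_3$, and fix everything except $\sigma\in\{0,1\}^F$. All these configurations are admissible and have the same $Z$. This subsection uses only (2.4) for $x,y\in F$.

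Let $\hat G^0$ correspond to $\sigma=0$. Let $\Gamma$ be the off-diagonal part of its restriction to $F$, and put $\tau_k=b_k/(1+b_k\hat G^0(k,k))$. The reciprocal of the denominator is $1-b_k\hat G(k,k)$, evaluated with only the bit $k$ equal to one. So the denominator and $\tau_k$ both have modulus in $[c/A,CA]$.

For $\zeta$ in the polydisc $\mathbb D=\{\zeta\in\mathbb C^F:|\zeta_k|\le2A\}$, regard $\tau\zeta$ as a diagonal matrix on $F$ and define
$$\hat G(\zeta)=\hat G^0-\hat G^0\tau\zeta(1+\Gamma\tau\zeta)^{-1}1_F\hat G^0,\qquad W(\zeta)=(1+\Gamma\tau\zeta)^{-1}1_F\hat G^0Z .$$
For $\zeta=\sigma$ the first expression is the true $\hat G$, by the resolvent identity. Thus $M$ extends analytically to $\mathbb D$. The rows $W_k$ of $W$ satisfy
$$W_k(\sigma)\phi=(1+b_k\sigma_k\hat G^0(k,k))\,u_\phi(k).$$
If $\zeta,\zeta'\in\mathbb D$ agree outside $S\subset F$, then
$$M(\zeta)-M(\zeta')=\sum_{k\in S}\tau_k(\zeta_k-\zeta_k')W_k(\zeta)^{\mathsf T}W_k(\zeta'),\tag{2.7}$$
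$$\|W(\zeta)\phi-W(\zeta')\phi\|\le\theta^{10}\max_{k\in S}|W_k(\zeta')\phi|.\tag{2.8}$$
The first formula is the resolvent identity. The second follows from $W(\zeta)-W(\zeta')=-(1+\Gamma\tau\zeta)^{-1}\Gamma\tau(\zeta-\zeta')W(\zeta')$.

For fixed $\phi$ we call $a_k(\sigma)=|\tau_k|\,|W_k(\sigma)\phi|^2$ the *influence* of $k$. A *subcube* of $\{0,1\}^F$ is obtained by fixing some of the bits.

**Lemma 2.3.** *Given $\phi$ and $a>0$, every subcube can be partitioned into subcubes on which $a_k\le2a$ for all unfixed $k$ and $a_k\ge a/2$ for all newly fixed $k$.*

*Proof.* Evaluate the influences with the unfixed bits set to zero. If the largest influence of an unfixed site exceeds $a$, split according to that bit, and repeat.

By (2.8), changing bits with $\sqrt{a_k}\le\alpha$ changes every $\sqrt{a_{k'}}$ by at most $\theta^9\alpha$. So if $k$ is selected with $\sqrt{a_k}=\alpha$, all later maxima are at most $2\alpha$. The remaining changes, including the final insertion of the unfixed bits, move $\sqrt{a_k}$ by at most $4A\theta^9\alpha$. The bound for unfixed sites follows from the stopping rule and (2.8). ∎

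**Lemma 2.4.** *Let $S\subset F$ and $a_k\in[-1,1]$. Let $f$ be analytic in $|\zeta_k|\le2A$, $k\in S$, with $|f(\zeta)e^{i\sum a_k\zeta_k}|\le B$. Then $|\mathbb Ef(\sigma)|\le CB\exp(-c\sum a_k^2)$.*

*Proof.* Write $f=e^{-i\sum a_k\zeta_k}\sum_\alpha f_\alpha\zeta^\alpha$ with $|f_\alpha|\le B(2A)^{-|\alpha|}$. By independence,
$$|\mathbb Ef|\le B\prod_{k\in S}\big(|\mathbb Ee^{-ia_k\sigma_k}|+A^{-1}\big).$$
Now use $|\mathbb Ee^{-ia_k\sigma_k}|\le e^{-ca_k^2}$ and $|S|\le A$. ∎

### 2.4. Many free sites of prescribed amplitude

For the rest of Section 2, let $L,\varepsilon,\mathbb T$ be as in Theorem 1.5. Let $\ell$ be the least power of two above $(\log L)^{8/\nu}$, and put
$$\ell'=\lceil(\log L)^{1/2}\rceil,\qquad t=\lceil L^{1+2\beta}\rceil .$$
By Lemma 2.1 and (2.3),
$$\mathbb P(|T|>t)\le\exp(-L^{1+3\beta/2}).\tag{2.9}$$

For a signed coordinate vector $e$, an *$e$-path* has steps $e$, $2e$, or $e\pm e_j$ with $e_j\perp e$. The equation at $x+e$ gives the *cone property*: if $|(H-E)u(x+e)|\le|u(x)|/2$, then one such step leads to a site $x'$ with $|u(x')|\ge c_0|u(x)|$. An $e$-path of such steps is called a *chain*.

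The next lemma is proved in Appendix B.

**Lemma 2.5.** *If $E_0$ is small enough, there is a notion of good site with these properties.*

1. *Whether $k$ is good depends only on the pairs and bits in $\Lambda_{3\ell}(k)$, and not on $\sigma_k$.*
2. *For admissible configurations and good $k\notin T_3$, we have $c\le\hat G(y,k)\le C$ for $|y-k|\le3$.*
3. *With probability at least $1-e^{-(\ell')^c}$, all $e$-paths of $\ell'$ sites from a given site contain a good site.*

From now on $F$ is the $\mathcal F$-measurable set of good free sites outside $T_3$. On $F$ we have $\tau_k\asymp1$ and $a_k\asymp|u_\phi(k)|^2$.

**Proposition 2.6.** *Outside an event of probability $e^{-L^{1+4\beta}}$ the following holds if $|T|\le t$. Every $\phi$ with $\varepsilon^{-1/10}\le\|\phi\|\le\varepsilon^{-1}$ and $\|M\phi\|\le e^\ell$ satisfies*
$$\sum_{k\in F:\ a_k<1/4}a_k^2\ge L^{1+4\beta}.$$

*Proof.* Put $u=u_\phi$, $\eta=1/\ell$, $r=\ell^{9d}$ and $K=\lceil L^{1+5\beta}\rceil$. Let $B(y)$ be the Euclidean ball of radius $r$ about $y$.

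*Step 1: branching chains.* By (2.5), $|(H-E)u|\le e^\ell$ everywhere and $|u(x_0)|\ge e^{L/11}$ for some $x_0$. Starting at $x_0$, we can therefore apply the cone property $cL$ times while keeping $|u|\ge e^{L/20}$.

Let $x$ be a site so reached, let $h\ge1000$, and put $h_j=j(2h+2)$ for $30\le j\le450$. Follow chains from $x$ in the six directions $\pm e_1,\pm e_2,\pm e_3$ until their distance from $x$ is $h_j$ or $h_j+1$. The displacement $y$ of an $e$-path satisfies $y\cdot e=|y|$ and $\sum_i|y_i|\le2|y|$. Hence each endpoint has at most one of the other five within distance $h_j/10$. So three of them are pairwise more than $2h$ apart.

Varying $j$, we find $1200$ disjoint cubes of radius $h$ in $\Lambda_{1000h}(x)$, whose centres are reached in at most $1000h$ steps. Iterate this from a power of $1000$ of order $cL$ down to radius $1000$. The final centres form a set $X$ with
$$|X|\ge cL^\gamma,\qquad\gamma=\frac{\log1200}{\log1000}>1+5\beta .$$
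A cube of radius $1000^j$ contains at most $C\,1200^j$ points of $X$. Therefore
$$\sup_y\sum_{x\in X}(1+|x-y|)^{1-d}\le C.\tag{2.10}$$

*Step 2: a large boundary.* Let $D$ be the component of $x_0$ in $\{y:\|u\|_{B(y)}>\eta\}$. It contains $X$. By (2.1), $|u|\le\eta$ at distance more than $L\ell$ from $T$. So $D$ has diameter at most $CtL\ell\ll L^3$, and we may regard it as a subset of $\mathbb Z^d$.

Let $\partial D$ consist of the neighbours of $D$ in the infinite component of its complement. This set is $*$-connected, that is, connected when diagonal steps are allowed [T]. Every ray from $x\in X$ passes within distance $C$ of $\partial D$. Adding solid angles gives $\sum_{y\in\partial D}(1+|x-y|)^{1-d}\ge c$. Summing over $x$ and using (2.10), we obtain $|\partial D|\ge cL^\gamma$.

Partition $\mathbb T$ by a grid into cells with sides between $r$ and $2r$. Call a cell *clean* if all $e$-paths of $\ell'$ sites starting within distance $2r$ of it contain a good site. These events have bounded range of dependence on the grid of cells, and they fail with probability $o(1)$.

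There are at most $|\mathbb T|C^j$ $*$-connected families of $j$ cells. So, with probability at least $1-|\mathbb T|e^{-j}$, half the cells of each such family are clean. Apply this with $j=\lfloor cL^\gamma r^{-d}\rfloor$. We obtain $2K$ points of $\partial D$ in clean cells, at distance more than $10r$ from each other and from $T$.

*Step 3: an alternative.* For each of these points $y$ we have $\|u\|_{B(y)}\le\eta$, and $|u(x)|>\eta$ for some $x$ with $\|x-y\|\le r+1$. Choose $e$ maximising $(y-x)\cdot e$. Every step of an $e$-path has non-negative inner product with $y-x$. A chain of $\ell^{4d}$ steps from $x$ therefore stays within Euclidean distance $r+2$ of $y$. Such a chain exists because $(H-E)u=0$ there.

Any $\ell'$ consecutive sites of the chain include a good one. Let $C_1$ be a large constant. If some good site of the chain has $|u|\le C_1\eta$, then the first such site has $|u|\ge c_0^{\ell'}\eta$. Hence one of the following holds.

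* (I) At least $K$ good sites outside $T_3$ satisfy $c_0^{\ell'}\eta\le|u|\le C_1\eta$.
* (II) There are $y_1,\dots,y_K$, at distance more than $10r$ from $T$, with $|u|\le\eta$ on all $B(y_i)$. Moreover, $|u|>C_1\eta$ at $K\ell^{4d-1}$ or more good sites within Euclidean distance $r+2$ of these points.

*Step 4: passing to free sites.* Fix a candidate for $T$ and an admissible configuration. Then $u_\phi$ and the good sites do not depend on the marks. By the bound on sign patterns, at most $L^{Ct}$ sets of sites occur in (I) as $\phi$ varies. At most $L^{CK}$ occur in (II) as $\phi$ and the $y_i$ vary.

Apply (2.2) to these sets and sum over the $L^{Ct}$ candidates for $T$. Outside an event of probability $\exp(-cK\ell^{-2d})$, the set in (I) contains $cK\ell^{-2d}$ free sites, and the set in (II) contains $K\ell$ free sites. Since $c_0^{\ell'}\eta=L^{-o(1)}$, case (I) gives the assertion.

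*Step 5: case (II) is improbable.* Condition on $\mathcal F$ and fix $y_1,\dots,y_K$. Let $F'$ consist of the sites of $F$ within Euclidean distance $r+2$ of these points, and condition on all bits outside $F'$. For $k\in F'$ choose $k^*\in\bigcup_iB(y_i)$ with $|k-k^*|\le3$. If a prime indicates that the bits in $F'$ are zero, then
$$u_\phi=u_\phi'-\hat G'q,\qquad q_k=b_k\sigma_ku_\phi(k)\quad(k\in F').$$

By Lemma 2.5 and (2.4), the matrix $(\hat G'(k^*,j))_{k,j\in F'}$ and its inverse are bounded on $\ell^\infty$. So there is a unique $\tilde q$ on $F'$ such that $\tilde u=u_\phi'-\hat G'\tilde q$ vanishes at all $k^*$. Both $\tilde q$ and $\tilde u$ are linear in $\phi$, and they do not depend on the bits in $F'$.

In case (II) we have $|u_\phi(k^*)|\le\eta$ for all $k\in F'$. Hence
$$|\tilde u(k)-u_\phi(k)|+|\tilde q_k-b_k\sigma_k\tilde u(k)|\le C\eta .$$
For large $C_1$ it follows that $|\tilde u(k)|>C_1\eta/2$ at $K\ell$ sites or more. At each such site, $\sigma_k=1$ holds exactly when $|\tilde q_k|>b_k|\tilde u(k)|/2$.

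As $\phi$ varies, these inequalities have at most $L^{Ct}$ patterns. A pattern which prescribes $K\ell$ bits is matched with probability at most $e^{-cK\ell}$. Summing over the patterns and the $y_i$ gives $L^{CK}e^{-cK\ell}\le e^{-K}$. ∎

### 2.5. A deformed Gaussian integral

Fix everything except the bits in $F$, and assume $|T|\le t$. An index $z$ means that $E$ is replaced by $z$, with $Z$ unchanged. For $|z-E|\le\varepsilon^{1/2}$ and $\zeta\in\mathbb D$, the quantities $\hat G_z,M_z,W_z,\tau_z$ are analytic. They and their $z$-derivatives are bounded by $\theta^{-9}$, and (2.7) remains valid.

Let $z\in\mathbb B$. Then $\operatorname{Im}M_z(\sigma)\le-c\varepsilon$. With $f=Z^{\mathsf T}\hat G_z\delta_0$, the resolvent identity gives
$$(H-z)^{-1}(0,0)=\frac{\mathcal N_z}{\det M_z},\qquad\mathcal N_z=\hat G_z(0,0)\det M_z+f^{\mathsf T}\operatorname{adj}(M_z)f .$$
Moreover $1/\det M_z=(i/\pi)^\rho\int_{\mathbb C^\rho}e^{-i\bar\phi^{\mathsf T}M_z\phi}d\phi$. If $\rho=0$, the integral means evaluation at $\phi=0$.

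We deform the contour by means of the $\phi$-dependent matrix
$$g=\theta^{-20}\varepsilon+\frac1{1+\|\phi\|^2}+\sum_{k\in F}\frac{W_k^{\mathsf T}W_k}{1+(W_k\phi)(W_k\bar\phi)} .$$
For $\zeta=\sigma$ it is real and positive definite. Set
$$\tilde\phi=\bar\phi-i\theta g^{-1}M\bar\phi,\qquad I_z(\phi,\zeta)=\Big(\frac i\pi\Big)^\rho\mathcal N_z\det\Big(\frac{\partial\tilde\phi}{\partial\bar\phi}\Big)e^{-i\tilde\phi^{\mathsf T}M_z\phi}.$$
The first term of $g$ ensures that, for $z\in\mathbb B$,
$$\|g^{-1/2}(M_z-M)\phi\|\le3\theta\sqrt\varepsilon\,\|\phi\|,\qquad\|g^{-1/2}(M_z-M)g^{-1/2}\|\le1.\tag{2.11}$$
So the exponential is at most $e^{-c\varepsilon\|\phi\|^2}$ along the linear homotopy from $\bar\phi$ to $\tilde\phi$, and the other factors grow polynomially. The holomorphic form $e^{-i\tilde\phi^{\mathsf T}M_z\phi}d\tilde\phi\wedge d\phi$ on $\mathbb C^{2\rho}$ is closed. Stokes' theorem yields
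$$(H-z)^{-1}(0,0)=\int I_z(\phi,\sigma)\,d\phi,\qquad z\in\mathbb B.\tag{2.12}$$

For $\sigma\in\{0,1\}^F$ define $\xi=g^{-1/2}M\phi$ and
$$\mathcal D(\phi,\sigma)=\det(g+Mg^{-1}M)\exp\big(-\theta\|\xi\|^2/8-\theta\varepsilon\|\phi\|^2\big).$$

**Lemma 2.7.** *For every $\sigma$ we have $\int_{\|\phi\|\le1/\varepsilon}\mathcal D\,d\phi\le e^{t\ell}$.*

*Proof.* Split the domain according to the dyadic sizes of $1+\|\phi\|^2$ and of all $1+|W_k\phi|^2$. By the bound on sign patterns there are at most $L^{Ct}$ pieces. On each piece, $g$ is within a factor two of a constant matrix $g_0$, and
$$\bar\phi^{\mathsf T}g_0\phi\le2\theta^{-20}\varepsilon\|\phi\|^2+2(1+|F|).$$
With $Q=g_0+Mg_0^{-1}M$ this gives $\mathcal D\le C^t\det Q\,\exp(-\theta^{22}\bar\phi^{\mathsf T}Q\phi)$. The integral of the right side is at most $(C\theta^{-22})^t$, whatever $Q$ is. ∎

**Lemma 2.8.** *The bound*
$$|I_z(\phi,\sigma)|\le e^{t\ell}e^{-\theta\|\xi\|^2/8}\,\mathcal D(\phi,\sigma)\tag{2.13}$$
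*holds (a) for $z\in\mathbb B$, and (b) for $|z-E|\le\varepsilon^{1/2}$ and $\|\phi\|\le\varepsilon^{-1/10}$.*

*(c) Let $z\in\mathbb B$, $\|\phi\|\le\varepsilon^{-2/3}$, and $a_k=a_k(\sigma)\le1$ for all $k\in S\subset F$. Then the right side of (2.13) also bounds $|I_z(\phi,\zeta)e^{i\sum_Sa_k\zeta_k}|$ for all $\zeta\in\mathbb D$ which agree with $\sigma$ outside $S$.*

*Proof.* We begin with (c). Let $g_0=g(\phi,\sigma)$ and $\tilde M=g_0^{-1/2}M(\sigma)g_0^{-1/2}$. We use real coordinates in which $g_0$ is the identity, but $\|\phi\|$ keeps its original meaning.

In these coordinates $\|W_k\|\le(1+|W_k\phi|^2)^{1/2}$ for every $k$, and this is at most $C$ on $S$. By (2.8), passing from $\sigma$ to $\zeta$ changes each of $W_k$, $W_k\phi$ and $W_k\bar\phi$ by $O(\theta^{10})$. Hence $g(\zeta)=1+O(\theta)$, and the derivative of $g(\zeta)$ in $\bar\phi$ has norm $O(A)$. By (2.7) and (2.11),
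$$M_z(\zeta)=\tilde M+O(A^C),\qquad M_z(\zeta)\phi=\xi+O\big(A^C+\theta\sqrt\varepsilon\|\phi\|\big).$$
Likewise $M(\zeta)=\tilde M+O(A^C)$ and $M(\zeta)\bar\phi=\bar\xi+O(A^C)$. Since $\varepsilon\|\phi\|\le\varepsilon^{1/3}$, (2.7) at energy $z$ gives
$$\bar\phi^{\mathsf T}\big(M_z(\zeta)-M_z(\sigma)\big)\phi=\sum_{k\in S}a_k(\zeta_k-\sigma_k)+O(1).$$
The exponent in $I_z$ is $-i\bar\phi^{\mathsf T}M_z\phi-\theta(M\bar\phi)^{\mathsf T}g^{-1}M_z\phi$. After adding $i\sum_S a_k\zeta_k$, its real part is therefore at most
$$C-\theta\|\xi\|^2/2-c\varepsilon\|\phi\|^2.$$

For the prefactors we use $|\det(X\tilde M+Y)|\le(\|X\|+\|Y\|)^\rho\det(1+|\tilde M|)$, which follows by factoring out $1+|\tilde M|$. The Jacobian matrix has this form with $\|X\|\le1$ and $\|Y\|\le C(1+\theta^{1/2}\|\xi\|)$. The same factorisation applies to the adjugate. Together with $g_0\ge\varepsilon$ it gives
$$|\mathcal N_z|\le\varepsilon^{-2}A^{Ct}\det g_0\,\det(1+|\tilde M|).$$
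Finally,
$$\det g_0\,\det(1+|\tilde M|)^2\le2^\rho\det(g_0+Mg_0^{-1}M),\qquad(1+\theta^{1/2}\|\xi\|)^\rho\le(Ct)^te^{\theta\|\xi\|^2/4}.$$
This proves (c).

For (a) take $S=\emptyset$. The restriction on $\|\phi\|$ is then not needed. In (b) we have $g_0\ge\varepsilon^{1/5}/2$, so the left sides of (2.11), $\bar\phi^{\mathsf T}(M_z-M)\phi$ and $\varepsilon\|\phi\|^2$ are all $O(1)$. The same proof applies. ∎

### 2.6. Averaging

Let $z\in\mathbb B$. By (2.9), the event $|T|>t$ contributes at most $\varepsilon^{-1}\exp(-L^{1+3\beta/2})$ to $m_{\mathbb T}(z)$. On its complement we split (2.12) into three ranges.

*Large $\phi$.* For $\|\phi\|>\varepsilon^{-2/3}$ use Lemma 2.8(a) and $\det(g+Mg^{-1}M)\le\varepsilon^{-2t}$. The factor $e^{-\theta\varepsilon\|\phi\|^2}$ makes this part smaller than $e^{-L^2}$.

*Intermediate $\phi$.* Fix $\phi$ with $\varepsilon^{-1/10}\le\|\phi\|\le\varepsilon^{-2/3}$. Partition $\{0,1\}^F$ by Lemma 2.3 with $a=1/2$. All sites with $a_k<1/4$ remain unfixed. On each subcube, Lemmas 2.8(c) and 2.4 apply with any of its points as $\sigma$. Averaging over that point gives
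$$|\mathbb E_\sigma I_z(\phi,\sigma)|\le Ce^{t\ell}\,\mathbb E_\sigma\Big[\mathcal D(\phi,\sigma)\exp\Big(-\theta\|\xi\|^2/8-c\sum_{a_k<1/4}a_k^2\Big)\Big].$$
If $\|M\phi\|>e^\ell$, then $\|\xi\|\ge\theta^3e^\ell$ and the exponential is at most $e^{-L^2}$. Otherwise Proposition 2.6 applies outside its exceptional event. Now integrate over $\phi$ by Lemma 2.7, which also holds on that event. The total contribution to $m_{\mathbb T}(z)$ is at most
$$Ce^{2t\ell}e^{-cL^{1+4\beta}}\le e^{-L^{1+3\beta}}.$$

*Small $\phi$.* By Lemmas 2.8(b) and 2.7, the range $\|\phi\|<\varepsilon^{-1/10}$ contributes a function which is analytic and bounded by $e^{2t\ell}$ on $|z-E|\le\varepsilon^{1/2}$. Let $P$ be its Taylor polynomial of degree $\lfloor L\rfloor$ at $E$. The remainder on $\mathbb B$ is at most $e^{-cL^2}$.

It remains to compare $m_{\mathbb T}$ with $m$. Use the same potential for both operators on $\Lambda_{L^3/3}$. If $|T|\le t$, there is an integer $h\in[L^3/8,L^3/4]$ such that $T$ avoids the annulus $\big||x|-h\big|\le cL^3/t$. For $u=(H_{\mathbb T}-z)^{-1}\delta_0$, (2.1) gives $|u(x)|\le\frac12\|u\|_{\Lambda_{\ell+1}(x)}$ in this annulus. Hence $1_{\Lambda_h}u$ solves the resolvent equation on $\mathbb Z^d$ up to an error $e^{-L^{3/2}}$. The two Green functions then differ by at most $\varepsilon^{-1}e^{-L^{3/2}}$. Together with (2.9), this proves Theorem 1.5. ∎

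## 3. Proof of Theorems 1.1 and 1.2 and of Corollary 1.3

*Proof of Theorem 1.1.* Apply Theorem 1.5 with $\varepsilon_j=2^{-j}$, obtaining discs $\mathbb B_j$ and polynomials $P_j$. The intersection $\mathbb B_j\cap\mathbb B_{j+1}$ contains a disc of radius $\varepsilon_j/4$. On it, $|P_j-P_{j+1}|\le2e^{-cj^{1+\beta}}$. The degrees are $O(j)$, so
$$|P_j-P_{j+1}|\le C^je^{-cj^{1+\beta}}\qquad\text{for }|z-E|\le4\varepsilon_j.$$
By Cauchy's estimate, for every $k$ the suprema of $|P_j^{(k)}-P_{j+1}^{(k)}|$ over $|z-E|\le3\varepsilon_j$ are summable in $j$. Also $m^{(k)}-P_j^{(k)}$ is uniformly bounded at $E+iy$ for $y\in[\frac54\varepsilon_j,\frac52\varepsilon_j]$.

Thus every derivative of $m$ is bounded on $[-E_0,E_0]+i(0,1]$. Stieltjes inversion gives the theorem, and also
$$|\operatorname{Im}m(E+iy)-\pi n(E)|\le Cy\qquad(|E|<E_0,\ 0<y\le1).\tag{3.1}$$
∎

*Proof of Theorem 1.2.* By (3.1), a lower bound at one sufficiently fine scale is enough. Let $E>0$ be small, and put
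$$\mu=\frac E{d+2},\quad R=\Big\lceil\frac\pi{2\sqrt\mu}\Big\rceil,\quad\ell=R^{10d},\quad L=\ell^{100d},\quad\varepsilon=e^{-L},\quad s=L^{3/4}.$$
Keep $\ell'=\lceil(\log L)^{1/2}\rceil$. We work on the torus of side $L^3$, with $A$, $\theta$ and the free sites defined from this new $\ell$. Let $F$ be the set of free sites outside $\Lambda_\ell$, and let $H^0$ be $H$ with the bits in $F$ set to zero. The two lowest eigenvalues are denoted by $\lambda_1<\lambda_2$.

We twice use the following counting bound. If changing at most $j$ bits carries every configuration of an event $\mathcal A$ into $\mathcal A'$, then
$$\mathbb P(\mathcal A')\ge(C|\mathbb T|)^{-j}\,\mathbb P(\mathcal A).\tag{3.2}$$

*Step 1: a single well.* Consider the conditions

* (a) $V\le\mu/2$ on $\Lambda_R$;
* (b) $H^0_{\mathbb T\setminus\Lambda_R}\ge1/R$;
* (c) every cube of radius $\ell'$ contains a zero bit.

Condition (b) is independent of (a). It has probability $1-o(1)$, by the Lifshitz bound for the potential with all marked bits set to zero. Condition (a) forces the bits in $\Lambda_R$ to vanish, so (c) has conditional probability $1-o(1)$. By (V1'), all three hold with probability at least $e^{-R^{d+1}}$.

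The two lowest eigenvalues of $-\Delta$ restricted to a cube of radius $R(1+o(1))$ are $(d+o(1))\mu$ and $(d+3+o(1))\mu$. So (a) gives $\lambda_1<E$.

Now assume only (b), and let $u$ be normalised with $\langle u,Hu\rangle\le2E$. Apply (b) to $u$ times a cutoff of slope $R^{-0.9}$. This shows that $u$ has mass $O(R^{-0.8})$ outside $\Lambda_{R+R^{0.9}}$. A second cutoff confines $u$ to $\Lambda_{R+3R^{0.9}}$ and increases $\|\nabla u\|$ by $O(R^{-1.3})$. By the min-max principle,
$$\lambda_2\ge E+\mu/2.\tag{3.3}$$

If also $\lambda_1\le E$, the normalised ground state $\psi>0$ has half its mass in $\Lambda_{2R}$. It satisfies
$$\psi^2\le CR^{-d},\qquad\psi(x)\le R^Ce^{-c|x|/R},\qquad\psi(x)\le C\psi(y)\ \text{ for }x\sim y.$$
These follow from the heat kernel bound at time $R^2$, the Combes–Thomas bound, and the eigenvalue equation, respectively.

Adding $b'\asymp1$ to $V_k$ moves $\lambda_1$ to $\lambda_1'$, where
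$$c\,\psi(k)^2\le\lambda_1'-\lambda_1\le C\psi(k)^2.\tag{3.4}$$
The upper bound is variational. For the lower bound, use $\psi(k)^2/(\lambda_1'-\lambda_1)=1/b'+G^\perp(k,k)$, where $G^\perp$ is the resolvent at $\lambda_1'$ on $\psi^\perp$. By (3.3), $G^\perp\le C(-\Delta+E)^{-1}$, and this operator has bounded diagonal for $d\ge3$.

*Step 2: coarse tuning.* Start from (a)–(c) and change zero bits to one, which preserves (b). Suppose $\delta=E-\lambda_1>e^{-s}$. Put $h=\max(R,\log(1/\delta))$ and $a=C^{-\ell'}\min(\delta,R^{-d})$ with $C$ large.

By Step 1, the set $\{\psi^2>a\}$ has at least $ch^d$ points and diameter $o(L^3)$. So it has at least $ch^{d-1}$ boundary sites, and $\psi^2\asymp a$ at each of them. By (c), there are $h^{d-1}L^{-o(1)}$ sites within distance $\ell'$ of this boundary whose bits were initially zero.

By (3.4), raising one of these bits decreases $\delta$ by at least $L^{-o(1)}\min(\delta,R^{-d})$ and by at most $\delta/2$. The number of bits used before reaching the current $\delta$ is therefore at most $(R^{d-2}+h)L^{o(1)}$. This is less than the number available, so we can continue until $\delta\le e^{-s}$. By (3.2),
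$$\mathbb P\big(\text{(b) holds and }E-e^{-s}\le\lambda_1\le E\big)\ge e^{-L^{0.76}}.$$

On this event $\lambda_1(H^0)\ge E-\theta$, by the decay of the ground state of $H^0$. Add $1$ to the potential at a maximum $x_0\in\Lambda_\ell$ of that ground state. With $Z=\delta_{x_0}$, (3.4) gives
$$H^0+ZZ^{\mathsf T}\ge E+cR^{-d}.\tag{3.5}$$
We fix $x_0$, losing a factor $|\mathbb T|$ in probability.

Condition (3.5) does not involve the bits in $F$, and we work on this event from now on. By the Combes–Thomas bound, (2.4) holds for $x,y\in F$. So Section 2.3 applies with $\rho=1$ and $\phi=1$. In particular $M$ is a real number. By (2.6),
$$\mathbb P\big(\text{(3.5) holds and }|M|\le\ell e^{-s}\big)\ge e^{-L^{0.77}}.\tag{3.6}$$

*Step 3: influences at every scale.* The function $u=\hat G\delta_{x_0}$ is positive and has comparable values at neighbouring sites. It satisfies $u(x_0)\ge c$ and $u(x)\le CR^de^{-c|x-x_0|/R^d}$. Also $\tau_k>0$ and $u(k)^2/\ell\le a_k\le\ell u(k)^2$.

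Put $a_+=e^{-s/2}$ and let $a\in[\varepsilon^2,a_+]$. The set $\{u^2>a/\ell\}$ contains $\Lambda_{cs}$ and has diameter $o(L^3)$. So it has at least $cs^2$ outer boundary sites. Call a configuration *rich* if, for every such $a$, at least $N_0=L^{3/2}\ell^{-3d}$ sites of $F$ satisfy $a/\ell^3\le a_k\le a$. Applying (2.2) for dyadic $a$, we see that richness fails with probability at most $e^{-N_0}$.

*Step 4: centring.* Partition $\{0,1\}^F$ by Lemma 2.3 at level $a_+$. On a resulting subcube with unfixed set $S$, (2.7) and (2.8) give constants $M_0$ and $\alpha_k\ge0$ with
$$M=M_0+\sum_{k\in S}\alpha_k\sigma_k+O(\theta a_+),\qquad a_k=\alpha_k+O(\theta a_+).$$
Put $a_-=a_+/|\mathbb T|^2$, $S_-=\{k\in S:\alpha_k\le a_-\}$ and
$$\overline M=M_0+\sum_{S\setminus S_-}\alpha_k\sigma_k+p\sum_{S_-}\alpha_k .$$

Keep only the subcubes which contain a rich configuration. In each of them, every interval $[a/(4\ell^3),a]$ with $a_-\le a\le a_+/4$ contains $N_0$ of the $\alpha_k$. Outside an event of probability $e^{-cN_0}$, each such interval contains at least $\ell^4$ of them with $\sigma_k=0$ and at least $\ell^4$ with $\sigma_k=1$.

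On the event in (3.6) we have $|\overline M|\le2|\mathbb T|a_-$. As long as $|\overline M|>\ell^4a_-$, changing one suitable bit outside $S_-$ multiplies $|\overline M|$ by at most $1-1/(4\ell^3)$. This stops after fewer than $\ell^4$ steps.

Now fix also the bits in $S\setminus S_-$. Let $\mathcal E$ be the union of the resulting subcubes with $|\overline M|\le\ell^4a_-$. By (3.2) and (3.6), $\mathbb P(\mathcal E)\ge e^{-L^{0.8}}$.

*Step 5: Fourier inversion.* Let $f(x)=\int(1-|y|)_+e^{ixy}dy$, so that $0\le f(x)\le C/(1+x^2)$. Then
$$\mathbb E\big[1_{\mathcal E}\,\varepsilon^{-1}f(M/\varepsilon)\big]=\int(1-\varepsilon|y|)_+\,\mathbb E\big[1_{\mathcal E}e^{iyM}\big]\,dy.\tag{3.7}$$

On each subcube of $\mathcal E$, the variance $v=p(1-p)\sum_{S_-}\alpha_k^2$ lies between $L^{1.4}a_-^2$ and $|\mathbb T|a_-^2$. So $|\overline M|$ and all $\alpha_k$ with $k\in S_-$ are $o(\sqrt v)$. For $|y|\le1/a_-$ the characteristic function of the linear part is bounded by $e^{-cvy^2}$. By the central limit theorem and dominated convergence, this range contributes $(\sqrt{2\pi}+o(1))v^{-1/2}$ to the conditional integral. The nonlinear remainder adds $O(\theta a_+/a_-^2)=o(v^{-1/2})$.

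For $1/a_-\le|y|\le1/\varepsilon$, partition further by Lemma 2.3 at level $1/(2|y|)$. By (2.7), (2.8) and Lemma 2.4, the conditional mean of $e^{iyM}$ is at most
$$C\exp\Big(-cy^2\sum_{a_k<1/(4|y|)}a_k^2\Big)$$
in modulus. At rich configurations this is at most $e^{-L^{1.4}}$. So this range contributes $O(\varepsilon^{-1}e^{-L^{1.4}})$ to (3.7).

Hence (3.7) is at least $e^{-L^{0.8}}$. Since $(H-E)u=M\delta_{x_0}$, we have $\operatorname{dist}(E,\operatorname{spec}H)\le C|M|$. By translation invariance,
$$|\mathbb T|\operatorname{Im}m_{\mathbb T}(E+i\varepsilon)\ge\mathbb E\Big[1_{\mathcal E}\frac{\varepsilon}{\varepsilon^2+CM^2}\Big]\ge ce^{-L^{0.8}}.$$
Theorem 1.5 and (3.1) now give $n(E)\ge e^{-L^{0.9}}\ge\exp(-E^{-500d^2})$. ∎

*Proof of Corollary 1.3.* Take $L=\mathcal L^{1/3}$. By Theorem 1.5 and (3.1), $\operatorname{Im}m_{\mathbb T}(E+i\varepsilon)=\pi n(E)+O(\varepsilon)$ near $I$. In particular, the normalised averaged counting measure gives mass $O(\sqrt\varepsilon)$ to the $\sqrt\varepsilon$-neighbourhoods of the endpoints of $J$. Outside these neighbourhoods, $1_J$ differs from its Poisson integral at height $\varepsilon$ by $O(\sqrt\varepsilon)$. Hence
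$$|\mathbb T|^{-1}\mathbb E\operatorname{Tr}1_J(H_{\mathbb T})=\int_Jn+O(\sqrt\varepsilon).$$
Since $\sqrt\varepsilon=o(|J|)$, the claim follows from Theorems 1.1 and 1.2. ∎

## Appendix A. Multiscale analysis

**Lemma A.1.** *In the setting of Section 2.1, let $t\in\mathbb N$ and $s=t^2\ell^{3d+2}$, and let $\mathbb T$ have side at least $s$. Then*
$$\mathbb P\big(|T|\le t,\ \operatorname{dist}(E,\operatorname{spec}H)\le e^{-s}\big)\le e^{-t}.$$

*Proof.* Fix a candidate for $T$ and an admissible configuration with such an eigenvalue. Put $J=t\ell^{3d}$. For $0\le j\le J$ let
$$O_j=\{x:\operatorname{dist}(x,T)>90\ell+2j\ell\},\qquad Q_j(\phi)=\|1_{O_j}u_\phi\|^2+\kappa\theta^{4j}\|\phi\|^2 .$$
Here $\kappa=e^{-C_2tJ\ell}$ with a large constant $C_2$. We call $O_j\setminus O_{j+1}$ the $j$-th shell. By (2.1), $Q_{j+1}\le\theta^4Q_j$.

Diagonalise the form $M$ relative to $Q_j$. Let $U_j$ be the span of the eigenvectors with eigenvalue at most $1/\theta$ in modulus, and let $\rho_j=\dim U_j$. The min-max principle and (2.6) give $t\ge\rho_0\ge\dots\ge\rho_J\ge1$.

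*Every shell contains an influential site.* Let $j<J$ and $\phi\in U_j$ with $Q_j(\phi)=1$. Then $|u_\phi|\le1$ on $O_J$, and $\|(H-E)u_\phi\|\le2\theta^{-3}$ by (2.5). Among any $CtJ\ell$ consecutive hyperplanes $\{x_1=\text{const}\}$, two adjacent ones lie in $O_J$. Solving the equation hyperplane by hyperplane gives $\|\phi\|\le C\|u_\phi\|\le e^{CtJ\ell}$.

For large $C_2$ we get $\kappa\|\phi\|^2\le1/4$. Hence $|u_\phi(k)|\ge1/A$ for some $k$ in the $j$-th shell. Call such a site *critical* if $\rho_j=\rho_{j+1}$. At least $J-t$ shells contain a critical site. Criticality does not depend on the marks. So by (2.2), outside an event of probability $e^{-ct\ell^d}$, at least $ct\ell^d$ shells contain a free critical site.

*A free critical site forces a bit.* Let $F$ be the set of all free sites in $O_0$, and fix everything else. Let $\mathcal B\subset\{0,1\}^F$ consist of the configurations with a given sequence $(\rho_j)$. Suppose $\sigma^*\in\mathcal B$ has a free critical site $k$ in shell $j$. Use coordinates orthonormal for the form $Q_j$ of $\sigma^*$, and let $\Pi$ project onto its space $U_j$.

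Let $\sigma\in\mathcal B$ agree with $\sigma^*$ outside $O_j$. By (2.7) and (2.8),
$$M(\sigma)-M(\sigma^*)=\sum_{i\in F\cap O_j\setminus O_{j+1}}\tau_i(\sigma_i-\sigma_i^*)W_i(\sigma^*)^{\mathsf T}W_i(\sigma^*)+O(\theta^3),\tag{A.1}$$
and this difference has norm at most $A^C$. By the resolvent identity and (2.4), the form $Q_j$ of $\sigma$ is at most $A^C$, so its form $Q_{j+1}$ is at most $A^C\theta^4$. Thus $M(\sigma)$ has at least $\rho_{j+1}=\operatorname{rank}\Pi$ eigenvalues of modulus at most $\theta^2$.

A unit vector $\phi$ in the corresponding spectral subspace has $\|M(\sigma^*)\phi\|\le A^C$. Hence $\|(1-\Pi)\phi\|\le A^C\theta$, and $\Pi$ maps that subspace onto $U_j$. Moreover
$$\Pi M(\sigma)\Pi\phi=\Pi M(\sigma)\phi-\Pi\big(M(\sigma)-M(\sigma^*)\big)(1-\Pi)\phi .$$
It follows that $\|\Pi M(\sigma)\Pi\|\le\theta^{1/2}$. On the other hand, $\|\tau_k\Pi W_k^{\mathsf T}W_k\Pi\|\ge A^{-C}$. By (A.1), no two such $\sigma$ can differ within shell $j$ exactly at $k$.

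*Conclusion.* Reveal the shells in order. Call a step *forced* if some $\sigma^*\in\mathcal B$ compatible with the past has a free critical site in the current shell. At a forced step, the conditional probability of remaining compatible with $\mathcal B$ is at most $\max(p,1-p)$. So the configurations of $\mathcal B$ with $ct\ell^d$ such shells have probability at most $e^{-ct\ell^d}$. There are at most $A^{Ct}$ choices of $T$ and $(\rho_j)$, and the lemma follows. ∎

*Proof of Lemma 2.1.* Put $\alpha=40d$. We claim that, for large $\ell$,
$$p_\ell\le\ell^{-3d\alpha}\quad\Longrightarrow\quad p_r\le e^{-\ell}\ \text{ for all integers }r\in[\ell^\alpha,\ell^{2\alpha}].\tag{A.2}$$

Embed $\Lambda_{r+1}$ in the torus of side $3r$ and take $t=\ell^{d+2}$. By (2.3) and Lemma A.1, with probability at least $1-e^{-\ell}$ we have $|T|\le t$ and $\|(H_{\mathbb T}-E)^{-1}\|\le e^s$. Here $s=\ell^{5d+6}\ll r^{1/4}$.

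Choose $h\in[r/4,3r/4]$ such that $T$ avoids the annulus $\big||x|-h\big|\le r/(10t)$. For any $u$, iterating (2.1) in this annulus gives
$$\|(H-E)1_{\Lambda_h}u\|\le r^C\big(A\|(H-E)u\|_{\Lambda_r}+e^{-r^{0.9}}\|u\|_{\Lambda_r}\big).$$
Multiplying by $e^s$ shows that $0$ is $r$-regular. This proves (A.2).

For a large $\ell_0$, the Lifshitz bound gives $H_{\Lambda_{\ell_0}}\ge2\ell_0^{-1/10}$ outside an event of probability $\exp(-\ell_0^{1/10})$. For $|E|\le\ell_0^{-1/10}$, the Combes–Thomas bound then implies regularity. So (A.2) applies at $\ell_0$.

The conclusion of (A.2) implies its hypothesis at scale $r$, and the iterated ranges cover all large integers. The lemma follows with $\nu=1/(2\alpha)$. ∎

## Appendix B. Good sites

*Proof of Lemma 2.5.* Fix a large power of two $r_0$, and decrease $E_0$ so that $E_0\le r_0^{-1/10}$. Call $k$ *good* if, for both values of $\sigma_k$,

* $H_{\Lambda_{r_0}(k)}\ge2r_0^{-1/10}$, and
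* for every power of two $r\in(r_0,\ell]$, all sites of $\Lambda_{2r}(k)$ are $r$-regular.

Property 1 is clear.

For property 2 let $h=\hat G(\cdot,k)$. On $\Lambda_{4\ell}(k)$ we have $(H-E)h=\delta_k$ and $|h|\le2A\le e^{\ell^{1/2}}$. If $|h|\le e^{r^{1/2}}$ on $\Lambda_{4r}(k)$, then (2.1) gives
$$|h|\le e^{r^{1/4}}+1\le e^{(r/2)^{1/2}}\qquad\text{on }\Lambda_{2r}(k).$$
By induction, $|h|\le e^{r_0^{1/2}}$ on $\Lambda_{4r_0}(k)$.

By the Combes–Thomas bound, $h$ differs on $\Lambda_3(k)$ from $(H_{\Lambda_{r_0}(k)}-E)^{-1}(\cdot,k)$ by $o(1)$ as $r_0\to\infty$. This Green function is at most $r_0$. Its path expansion has positive terms, so on $\Lambda_3(k)$ it is bounded below independently of $r_0$. This gives property 2.

For property 3, regard the first condition as the condition at scale $r_0$. The condition at scale $r$ depends on $\Lambda_{3r}(k)$ and fails with probability at most $Cr^de^{-r^\nu}$. A union bound excludes failures at scales $r\ge\sqrt{\ell'}$ within distance $2\ell'$ of the starting site, at a cost $e^{-(\ell')^c}$.

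If a path still has no good site, then for some $r<\sqrt{\ell'}$ a fraction at least $r^{-\nu/2}$ of its sites fails at scale $r$. This is because these fractions sum to less than one. Cut the path into $j\asymp\ell'/r$ blocks of $8r$ sites. Their initial points can be chosen in $(Cr)^{dj}$ ways. At least $cjr^{-\nu/2}$ of these points have a failing site within distance $16r$.

The path advances in direction $e$ at every step. So, for fixed initial points, these events are independent for blocks at least five apart. The total probability is at most
$$(Cr)^{dj}\,2^j\exp(-cjr^{\nu/2})\le e^{-j}\le e^{-c\sqrt{\ell'}},$$
provided $r_0$ is large. Summing over $r$ and $e$ finishes the proof. ∎
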